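\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{geometry,mathtools,amssymb,mathrsfs,esint,enumitem,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\dom}{\mathsf{dom}}
\newcommand{\ran}{\mathsf{im}}
\newcommand{\nul}{\mathsf{ker}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\DD}{\mathscr D}
\newcommand{\V}{\mathcal V}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title[Dirac operators on collapsed manifolds]{Quadratic estimates for Hodge--Dirac and spin Dirac operators on collapsed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

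\begin{document}
\begin{abstract}
On complete manifolds of dimension at most four with Ricci curvature bounded below, we prove quadratic estimates for the Hodge--Dirac operator with bounded, measurable, accretive coefficients, on forms of all degrees. The constants do not depend on injectivity radius or volume, and the estimates are global if $\Ric\ge0$. In higher dimensions it suffices to add a lower bound for the Weitzenb\"ock curvature on forms of one parity. In every dimension, we show that the Riesz transform of the Atiyah--Singer Dirac operator satisfies a Lipschitz estimate in the metric, with a lower Ricci bound as the only assumption on the complete background metric.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

On a complete Riemannian manifold $(M,g)$, quadratic estimates for the Hodge--Dirac operator $d+d^*$ follow from the spectral theorem. Much deeper is the estimate
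\begin{equation}\label{eq:QE}
\int_0^{t_0}\|t\Pi_B(I+t^2\Pi_B^2)^{-1}u\|^2\,\frac{dt}t\lesssim\|u\|^2,\qquad \Pi_B\coloneqq d+B^{-1}d^*B,
\end{equation}
for a bounded, measurable and accretive multiplier $B$ on differential forms. Axelsson, Keith and McIntosh~\cite{AKM} proved it, with $t_0=\infty$, on $\mathbb R^n$ and on closed manifolds. In degree zero it contains the solution~\cite{AHLMT} of the Kato square root problem. It also implies that the Riesz transform of $d+d^*$ is a Lipschitz function of the metric. For the Atiyah--Singer Dirac operator $\mathcal D_g$ the analogous estimate is
\begin{equation}\label{eq:Riesz}
\bigl\|\mathcal D_{\tilde g}(I+\mathcal D_{\tilde g}^2)^{-1/2}-\mathcal D_g(I+\mathcal D_g^2)^{-1/2}\bigr\|_{L^2\to L^2}\lesssim\|\tilde g-g\|_\infty ,
\end{equation}
for metrics $\tilde g$ with $\nabla\tilde g$ bounded. Bandara, McIntosh and Ros\'en~\cite{BMR} obtained it when $g$ has positive injectivity radius and both $\Ric$ and $\nabla\Ric$ are bounded.

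These proofs average sections componentwise, in frames or charts of uniform size. So do the related results on non-compact manifolds in~\cite{Mor,BM,AMR}; see also~\cite{Ban} for forms and for bi-Lipschitz changes of metric. The constants therefore degenerate when the manifold collapses. Brocchi and Ros\'en~\cite{BR} recently overcame this, for operators built from the gradient of functions, on manifolds made of thin cylinders. For forms and spinors it has remained open, as far as we know, whether a lower Ricci bound is enough.

Besides the lack of frames there is a second obstacle. The method of~\cite{AKM} needs the Dirac operator to control the covariant derivative on its range, and this fails already on Ricci-flat four-manifolds. As an illustration, take the Taub--NUT space, which has cubic volume growth. The $1$-form $\vartheta$ dual to its bounded Killing field satisfies $d^*d\vartheta=0$, and $\nabla\vartheta$ decays quadratically; see~\cite{Hit}. If $\chi_R$ is a cut-off at radius $R$, the exact $2$-form $\omega=d(\chi_R\vartheta)$ has
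\[
\|d^*\omega\|+R^{-1}\|\omega\|\lesssim R^{-1/2},\qquad\text{whereas}\qquad\|\nabla\omega\|\gtrsim1 .
\]

We prove the following two results, for complete manifolds with $\Ric\ge-t_0^{-2}$.
\begin{itemize}
\item Theorem~\ref{thm:hodge} gives \eqref{eq:QE} on forms of all degrees when $\dim M\le4$. In higher dimensions it gives \eqref{eq:QE} if the Weitzenb\"ock curvature has the same lower bound on the odd forms, or on the even forms. By~\cite{GM}, a lower bound for the curvature operator suffices.
\item Theorem~\ref{thm:spin} gives \eqref{eq:Riesz} in every dimension. This removes from~\cite{BMR} the injectivity radius, the upper Ricci bound and the bound on $\nabla\Ric$.
\end{itemize}
Both follow from Theorem~\ref{thm:main}, a quadratic estimate for Dirac operators on a bundle $E\oplus F$ which need to be coercive only on the half $E$.

Since the constants are uniform over all manifolds with $\Ric\ge-1$, we may rescale the metric. When the curvature bounds are zero, this yields $t_0=\infty$. In that setting we thus answer, for differential forms, McIntosh's question on homogeneous estimates on manifolds recalled in~\cite{BR}.

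The proof develops the main idea of~\cite{BR}. On a cylinder, only the horizontal part of a field enters the principal part. The vertical part obeys a Poincar\'e inequality without average, and becomes an error term. Moreover, following~\cite{Ros}, only the domain of the principal part is decomposed into sectors. A general bundle has no horizontal part, so we construct substitutes by minimising Ginzburg--Landau energies. Stability of the minimisers supplies the inequality without average (Proposition~\ref{prop:frames}). The resulting frames are not parallel, which creates a principal part of order zero. We control it by a Carleson condition in which capacity replaces volume.

The following consequences are derived in \S\ref{sec:hodge}.

\begin{cor}\label{cor:intro}
Let $M$ be complete, of dimension $n$, with $\Ric\ge-1$. Let $A$ and $B$ be bounded, pointwise accretive multipliers on $2$-forms and on all forms, respectively.
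\begin{enumerate}[label=(\roman*)]
\item If $n\le4$, then $\|(I+\Pi_B^2)^{1/2}u\|\eqsim\|u\|+\|du\|+\|d^*Bu\|$. If also $\Ric\ge0$, then
\[
\|(\Pi_B^2)^{1/2}u\|\eqsim\|du\|+\|d^*Bu\| .
\]
\item If $n\le4$, then \eqref{eq:Riesz} holds for the Hodge--Dirac operators of $g$ and of any measurable metric $\tilde g$ with $\|\tilde g-g\|_\infty\le1/2$.
\item For every $n$, we have $\|(I+d^*Ad)^{1/2}u\|\eqsim\|u\|+\|du\|$ on $1$-forms.
\end{enumerate}
The constants depend only on $n$ and on the bounds and accretivity of $A$ and $B$.
\end{cor}

We do not know whether \eqref{eq:QE} holds in all degrees under a Ricci bound alone when $n\ge5$. Unlike~\cite{AMR,BR}, we do not treat weights.

\subsubsection*{Structure of the paper}
Section~\ref{sec:prelim} sets up the geometry and states two estimates that do not involve $B$. Theorem~\ref{thm:main} is proved in \S\ref{sec:main}, and applied to forms and spinors in \S\ref{sec:appl}. The two unperturbed estimates are proved in Appendices~\ref{app:frames} and~\ref{app:hardy}.

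\section{Preliminaries}\label{sec:prelim}

\subsection{Manifold and dyadic cubes}
Unless stated otherwise, $M$ is a smooth, complete, connected manifold of dimension $n$ with $\Ric\ge-1$. We write $|U|$ for the measure of a set, $(\cdot,\cdot)$ for pointwise inner products, and $\langle\cdot,\cdot\rangle$, $\|\cdot\|$ for the $L^2$ product and norm. Let $E$ be a Hermitian bundle of rank $r$ with a metric connection $\nabla$, about whose curvature nothing is assumed. The space $H^1(E)$ has norm $\|u\|_{H^1}^2=\|u\|^2+\|\nabla u\|^2$. We use freely that $|d|u||\le|\nabla u|$, and that the truncation $u\mapsto u/\max(1,|u|)$ does not increase $|\nabla u|$.

\subsubsection{Dyadic system}
The measure is locally doubling. By~\cite[Theorem 11]{Chr}, in the local form of~\cite[\S4]{Mor}, there are $\varrho,\eta\in(0,1)$ and nested partitions $\DD_j$, $j\ge0$, of $M$ (up to null sets) into open cubes with the following properties. A cube $Q\in\DD_j$ has side length $\ell(Q)=\ell_j\coloneqq\varrho^j$. It lies between two balls with centre $z_Q$ and radii comparable to $\ell(Q)$. For $0<\nu<1$,
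\begin{equation}\label{eq:thin}
\psi_{Q,\nu}\coloneqq\min\Bigl\{1,\frac{\operatorname{dist}(\cdot,M\setminus Q)}{\nu\ell(Q)}\Bigr\}\quad\text{satisfies}\quad|Q\cap\{\psi_{Q,\nu}<1\}|\lesssim\nu^\eta|Q| .
\end{equation}
A cube remembers its generation: $Q\subseteq S$ includes $\ell(Q)\le\ell(S)$, and $Q\subsetneq S$ includes $\ell(Q)<\ell(S)$. We write $\ell=\ell(Q)$ when the cube is clear.

Let $\widehat Q$ be the ball with centre $z_Q$ and radius $\lambda\ell(Q)$. We fix $\lambda=\lambda(n)$ so large that the ball with centre $z_S$ and radius $(\lambda-1)\ell(S)$ contains the $\ell(S)$-neighbourhood of $S$, and also $\widehat Q$ for all $Q\subsetneq S$. Let $\chi_S$ be a cut-off that equals $1$ on this smaller ball, vanishes outside $\widehat S$, and has $|d\chi_S|\le1/\ell(S)$. We have $|\widehat Q|\eqsim|Q|$, and the balls $2\widehat Q$ of one generation have bounded overlap. Put
\[
\langle f\rangle_Q\coloneqq\fint_{\widehat Q}f,\qquad\|f\|_Q\coloneqq\langle|f|^2\rangle_Q^{1/2},\qquad\mathcal Mf(x)\coloneqq\sup_{Q\ni x}\langle|f|\rangle_Q .
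\]
The operator $\mathcal M$ is of weak type $(1,1)$ and bounded on $L^2$.

\subsubsection{Consequences of the Ricci bound}
The $L^1$ and $L^2$ Poincar\'e inequalities hold on the balls $\widehat Q$; see~\cite[\S5.6]{SC}. Hence every $H^1_{\rm loc}$ section $v$ of a bundle with metric connection satisfies
\begin{equation}\label{eq:poincare}
\bigl\||v|-\|v\|_Q\bigr\|_Q\lesssim\ell\|\nabla v\|_Q .
\end{equation}
Bochner's formula gives $\|\nabla df\|^2\le\|\Delta f\|^2+\|df\|^2$ for $f\in\dom(\Delta)$. For $\varphi\ge0$ and $s\eqsim\ell(Q)$, the heat kernel lower bound and Harnack inequality of~\cite{LY} give
\begin{equation}\label{eq:harnack}
\langle\varphi\rangle_Q\lesssim\inf_{2\widehat Q}e^{s^2\Delta}\varphi,\qquad\sup_{2\widehat Q}e^{s^2\Delta}\varphi\lesssim\inf_{2\widehat Q}e^{2s^2\Delta}\varphi .
\end{equation}
Finally, by~\cite[Theorem 6.33]{CC} there is a smooth $\chi$ with
\begin{equation}\label{eq:cutoff}
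\1_{\widehat Q}\le\chi\le\1_{2\widehat Q},\qquad|\Delta\chi|\lesssim\ell^{-2}.
\end{equation}

\subsubsection{Structural constants}
Implicit constants depend only on $n$, $r$ and, in \S\ref{sec:main}, on $C_0$, $\kappa_B$ and $\|B\|_\infty$. Other dependence is shown by a subscript.

\subsection{Estimates for unperturbed operators}
We regard an $N$-tuple $\sigma$ of sections of $E$ as a map $\mathbb C^N\to E$, with Hilbert--Schmidt norm $|\sigma|$. The next result replaces the splitting into horizontal and vertical fields.

\begin{prop}[Frames]\label{prop:frames}
Let $\Omega\subseteq M$ be bounded and open, and let $\tau>0$. There are subspaces $H^1(E)=\V_1\supseteq\dots\supseteq\V_{r+1}$ and $\sigma_1,\dots,\sigma_r\in H^1(E)^{40}$, with $|\sigma_m|\le1$, such that the following holds uniformly in $\Omega$ and $\tau$.
\begin{enumerate}[label=(\roman*)]
\item If $m\le r$ and $u\in\V_m$, then $\int|\nabla\sigma_m|^2|u|^2\lesssim\|u\|_{H^1}^2$.
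\item If $m\le r$ and $u\in\V_m$, then $u=\sigma_mf+u'$ with $u'\in\V_{m+1}$, where $|f|+|u'|\lesssim|u|$ and $\|f\|_{H^1}+\|u'\|_{H^1}\lesssim\|u\|_{H^1}$.
\item If $u\in\V_{r+1}$, then $\|u\|_{L^2(\Omega)}\lesssim\tau\|u\|_{H^1}$.
\end{enumerate}
\end{prop}

The proof is in Appendix~\ref{app:frames}. The energy density of a frame will act as a potential $W$, whose size on a cube we measure as follows.

\begin{define}[Capacity]\label{def:cap}
For $0\le W\in L^1(M)$, set
\[
\eps_Q^2\coloneqq\inf_{h\in H^1_{\rm loc}(M)}\bigl(\|1-h\|_Q^2+\ell^2\|dh\|_Q^2+\ell^2\|W^{1/2}h\|_Q^2\bigr),\qquad\capa(Q)\coloneqq\frac{\eps_Q^2|Q|}{\ell^2}.
\]
Given $\delta\in(0,1)$, write $Q\preceq S$ if $Q\subseteq S$ and $\sum_{Q\subseteq R\subseteq S}\eps_R^2\le\delta$.
\end{define}

Clearly $\eps_Q\le1$, and $\eps_{Q'}\lesssim\eps_Q$ for a child $Q'$ of $Q$. We fix $h_Q$, with $0\le h_Q\le1$, for which the expression in the infimum is at most $2\eps_Q^2$. (If $\eps_Q=0$, then $W=0$ on $\widehat Q$ and we take $h_Q=1$.)

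\begin{prop}[Hardy estimates]\label{prop:hardy}
Let $0\le\varphi\in H^1(M)$ and $\mathcal E(\varphi)\coloneqq\|\varphi\|_{H^1}^2+\int W\varphi^2$. Suppose that numbers $m_Q\ge0$ satisfy $\sum_{Q\preceq S}m_Q\le\capa(S)$ for every cube $S$. Then
\[
\sum_{\eps_Q^2>\delta}\frac{|Q|}{\ell(Q)^2}\|\varphi\|_Q^2+\sum_{\eps_Q^2\le\delta}m_Q\langle\varphi\rangle_Q^2\lesssim_\delta\mathcal E(\varphi),
\]
uniformly in $W$.
\end{prop}

The proof is in Appendix~\ref{app:hardy}.

\section{Quadratic estimates under one-sided coercivity}\label{sec:main}

\subsection{Main theorem}
Let $F$ be a second Hermitian bundle. Let $\Gamma u=c_0u+c_1\nabla u$ map sections of $E$ to sections of $F$, where $c_0,c_1$ are smooth bundle maps of norm at most $C_0$. By~\cite{Che}, the operator
\[
D\coloneqq\begin{bmatrix}0&\Gamma^*\\\Gamma&0\end{bmatrix}
\]
is essentially self-adjoint on $C_c^\infty(E\oplus F)$, so its closure has the maximal domain. For a bounded Lipschitz function $\chi$, the commutator $[D,\chi]$ is a multiplier with $|[D,\chi]|\lesssim|d\chi|$. We assume that every $u\in\dom(\Gamma)\cap\nul(\Gamma)^\perp$ lies in $H^1(E)$, with
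\begin{equation}\label{eq:coercive}
\|\nabla u\|\le C_0(\|\Gamma u\|+\|u\|).
\end{equation}
Nothing of this kind is assumed for $\Gamma^*$. Let $B\in L^\infty(\mathsf{End}(E\oplus F))$ be accretive on the range of $D$: for some $\kappa_B>0$,
\begin{equation}\label{eq:accretive}
\Real\langle BDz,Dz\rangle\ge\kappa_B\|Dz\|^2,\qquad z\in\dom(D).
\end{equation}

\begin{theorem}\label{thm:main}
Let $M$ be complete with $\Ric\ge-1$, and assume \eqref{eq:coercive} and \eqref{eq:accretive}. Then
\[
\int_0^1\|tDB(I+(tDB)^2)^{-1}v\|^2\,\frac{dt}t\lesssim\|v\|^2,\qquad v\in L^2(E\oplus F),
\]
and the same holds for $BD$. The constant depends only on $n$, $r$, $C_0$, $\kappa_B$ and $\|B\|_\infty$.
\end{theorem}

We recall from~\cite[Proposition 3.3]{AAM} that $DB$ and $BD$ are bisectorial, that $L^2=B\,\overline{\ran(D)}\oplus\nul(D)$, and that $BD$ on the first summand is similar to $DB$ on $\overline{\ran(D)}$. So it suffices to treat $DB$. The operators $P_t^B\coloneqq(I+(tDB)^2)^{-1}$ and $Q_t^B\coloneqq tDBP_t^B$ are uniformly bounded. Using also that $\|Dz\|\lesssim\|BDz\|$, we have
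\begin{equation}\label{eq:trivial}
\|Q_t^Bw\|\lesssim t\|DBw\|,\qquad\|Q_t^BDz\|\lesssim t^{-1}\|z\| .
\end{equation}

For $v\in L^2$ and $0<s\le1$, let $z=(u,y)$ be the orthogonal projection of $-sBQ_s^Bv$ onto $\nul(D)^\perp$. We call $z$ the \emph{corrector} of $v$ at scale $s$. By \eqref{eq:coercive},
\begin{equation}\label{eq:corrector}
v+Dz=P_s^Bv,\qquad\|u\|_{H^1}+\|\Gamma^*y\|+s^{-1}\|z\|+s\|DBP_s^Bv\|\lesssim\|v\| .
\end{equation}

\subsubsection*{Plan of the proof}
We replace $Q_t^B$ by local seminorms, and then argue by downward induction along the spaces $\V_m$. At step $m$ the frames $\sigma_1,\dots,\sigma_m$ are the horizontal directions, and $\V_{m+1}$ is vertical and already controlled. The principal part has a first order term $\gamma_Q$ and a zero order term $\mu_Q$. They are estimated in Propositions~\ref{prop:carleson} and~\ref{prop:capacity}, with test functions built from correctors as in~\cite{AHLMT,AKM}.

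\subsection{Localisation}
For $v\in L^2(\widehat Q;E\oplus F)$ define the seminorm
\[
\alpha_Q(v)\coloneqq\inf\bigl\{\ell\|DBw\|_Q+\ell^{-1}\|z\|_Q:\ v=w+Dz\text{ on }\widehat Q\bigr\},
\]
where $w\in\dom(DB)$ and $z\in\dom(D)$. The corrector of $\1_{\widehat Q}v$ at scale $\ell$ shows that $\alpha_Q(v)\lesssim\|v\|_Q$.

\begin{lemma}\label{lem:local}
If $v\in L^2$ and $\ell_{j+1}<t\le\ell_j$, then $\|Q_t^Bv\|^2\lesssim\sum_{Q\in\DD_j}|Q|\alpha_Q(v)^2$.
\end{lemma}

\begin{proof}
Let $\ell=\ell_j$. We need a Caccioppoli inequality. Suppose that $Dz=v'+w$ on an open set $U$, with $w\in\dom(DB)$. Let $0\le\chi\le1$ vanish outside $U$, with $|d\chi|\lesssim1/\ell$. Then
\begin{equation}\label{eq:cacc}
\|\chi Dz\|\lesssim a\coloneqq\|v'\|_{L^2(U)}+\ell\|DBw\|_{L^2(U)}+\ell^{-1}\|z\|_{L^2(U)}.
\end{equation}
Indeed, $\|D(\chi z)-\chi w\|\lesssim a$ and
\[
\langle B\chi w,D(\chi z)\rangle=\langle\chi DBw,\chi z\rangle+\langle[D,\chi]B\chi w,z\rangle ,
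\]
so \eqref{eq:accretive} gives $\|D(\chi z)\|^2\lesssim a\|D(\chi z)\|+a^2$.

Now take decompositions $v=w_Q+Dz_Q$ on $\widehat Q$ for which
\[
b^2\coloneqq\sum_{Q\in\DD_j}|Q|\bigl(\ell\|DBw_Q\|_Q+\ell^{-1}\|z_Q\|_Q\bigr)^2
\]
is finite. Let $(\pi_Q)$ be a partition of unity with $|d\pi_Q|\lesssim1/\ell$ and $\chi_Q=1$ on the support of $\pi_Q$. Put $w=\sum\pi_Qw_Q$ and $z=\sum\pi_Qz_Q$. By \eqref{eq:cacc} with $v'=v$, both $w$ and $Dz$ lie in $L^2$. Moreover
\begin{align*}
v&=w+Dz-\sum_Q[D,\pi_Q]z_Q,\\
DBw&=\sum_Q\pi_QDBw_Q+\sum_{Q,Q'}\pi_{Q'}[D,\pi_Q]B(w_Q-w_{Q'}).
\end{align*}
On $\widehat Q\cap\widehat{Q'}$ we have $w_Q-w_{Q'}=D(z_{Q'}-z_Q)$. So \eqref{eq:cacc}, with $v'=0$ and $\chi=\chi_Q\chi_{Q'}$, yields $\ell\|DBw\|\lesssim b$. Then $\|Q_t^Bv\|\lesssim b$ by \eqref{eq:trivial}, and we take the infimum.
\end{proof}

Fix $\tau>0$ and finitely many cubes of $\DD_0$. Let $\DD^*$ be the finite family of their subcubes with $\ell(Q)\ge\tau$. \emph{For the rest of this section, all sums over cubes run over $\DD^*$.} No constant will depend on this family. By \eqref{eq:trivial}, \eqref{eq:corrector} with $s=1$, and Lemma~\ref{lem:local}, Theorem~\ref{thm:main} follows from the two estimates
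\begin{align}
\sum_Q|Q|\,\alpha_Q(0,\Gamma u)^2&\lesssim\|u\|_{H^1}^2,&&u\in H^1(E),\label{eq:goal1}\\
\sum_Q|Q|\,\alpha_Q(v,0)^2&\lesssim\|v\|^2,&&v\in\overline{\ran(\Gamma^*)}.\label{eq:goal2}
\end{align}
Apply Proposition~\ref{prop:frames} with this $\tau$ and with $\Omega=\bigcup_{Q\in\DD^*}\widehat Q$. Let $(\mathrm I_m)$ be the statement that \eqref{eq:goal1} holds for $u\in\V_m$. Since $\alpha_Q(0,\Gamma u)\le\ell^{-1}\|u\|_Q$, part (iii) of that proposition gives $(\mathrm I_{r+1})$.

\subsection{Principal part approximation}
Fix $m\in\{0,\dots,r\}$ and \emph{assume $(\mathrm I_{m+1})$}. Put
\[
k\coloneqq40m,\qquad\Sigma\coloneqq(\sigma_1,\dots,\sigma_m)\colon\mathbb C^k\to E,\qquad W\coloneqq|\Sigma|^2+|\nabla\Sigma|^2 ,
\]
and use Definition~\ref{def:cap} with this $W$. For $m=0$, all $\mathbb C^k$-valued functions vanish and $\eps_Q=0$.

A \emph{pair} $X=(f,v)$ consists of a $\mathbb C^k$-valued function $f$ and a section $v$ of $E$. Its \emph{jet} $JX\coloneqq(df,v)$ is a section of $\mathcal J\coloneqq(T^*M\otimes\mathbb C^k)\oplus E$, a bundle of bounded rank with a metric connection. We call $X$ \emph{admissible} if $f\in H^1$ and $v\in\overline{\ran(\Gamma^*)}$, and \emph{regular} if $f\in H^2_{\rm loc}$ and $v\in H^1_{\rm loc}$.

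We have $\alpha_Q(v,\Gamma u)\lesssim\|v\|_Q+\ell^{-1}\|u\|_Q$, so this seminorm extends by continuity to all $u\in L^2(\widehat Q)$. We may therefore set
\[
\beta_Q(X)\coloneqq\alpha_Q\bigl(v,\Gamma(\Sigma f)\bigr),\qquad\beta_Q^0(X)\coloneqq\beta_Q(f-\langle f\rangle_Q,v).
\]
By the Poincar\'e inequality, $\beta_Q^0(X)\le C_1\|JX\|_Q$ with $C_1$ structural. Let $\theta\in(0,1)$ be a small parameter. Implicit constants do not depend on it until it is fixed.

\begin{define}[Principal part]
Let $\mu_Q\coloneqq\sup\{\beta_Q(c,0):c\in\mathbb C^k,\ |c|\le1\}$ and
\[
\gamma_Q\coloneqq\sup\bigl\{\beta_Q^0(X)-C_1\theta^{-1}\ell\|\nabla JX\|_Q:\ X\text{ regular},\ \|JX\|_Q\le1\bigr\}\in[0,C_1].
\]
\end{define}

Only almost parallel jets contribute to $\gamma_Q$, and no section of $\mathcal J$ is ever averaged. By homogeneity,
\begin{equation}\label{eq:gamma}
\beta_Q^0(X)\le\gamma_Q\|JX\|_Q+C_1\theta^{-1}\ell\|\nabla JX\|_Q\qquad\text{for regular }X.
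\end{equation}
Furthermore
\begin{equation}\label{eq:mu}
|\beta_Q(X)-\beta_Q^0(X)|\le\mu_Q|\langle f\rangle_Q|,\qquad|Q|\mu_Q^2\lesssim\capa(Q).
\end{equation}
For the second bound, write $c=(1-h_Q)c+h_Qc$ and use $|\Gamma(\Sigma h_Q)|\lesssim|dh_Q|+W^{1/2}h_Q$.

\begin{define}[Mollifier]
For an admissible pair $X=(f,v)$, let
\[
P_\ell X=(f_\ell,v_\ell)\coloneqq\bigl(e^{\ell^2\Delta}f,\ (I+\ell^2\Gamma^*\Gamma)^{-1}v\bigr),\qquad y_\ell\coloneqq\ell^2\Gamma v_\ell,
\]
so that $X-P_\ell X=(f-f_\ell,\Gamma^*y_\ell)$. With $\ell=\ell(Q)$, let
\[
e_Q(X)\coloneqq\ell^{-1}\|f-f_\ell\|_Q+\ell^{-1}\|y_\ell\|_Q+\ell\|\nabla JP_\ell X\|_Q .
\]
\end{define}

We compare $JX$ with $JP_\ell X$ by integration by parts. Let $f\in H^1$ and $y\in\dom(\Gamma^*)$. Let $\xi\in H^1_{\rm loc}(\mathcal J)$ satisfy $|\xi|\le1$ and $\ell\|\nabla\xi\|_Q\le1$. Moving the derivatives onto $\psi_{Q,\nu}\xi$ gives
\begin{equation}\label{eq:ibp}
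\Bigl|\fint_Q\psi_{Q,\nu}\bigl(J(f,\Gamma^*y),\xi\bigr)\Bigr|\lesssim\frac{\|f\|_Q+\|y\|_Q}{\nu\ell}.
\end{equation}

\begin{lemma}\label{lem:ppa}
Let $X$ be admissible. Then $P_\ell X$ is regular, $\sum_Q|Q|e_Q(X)^2\lesssim\|JX\|^2$, and
\begin{gather}
\beta_Q^0(X-P_\ell X)\lesssim e_Q(X),\qquad\|JP_\ell X\|_Q\lesssim\fint_Q|JX|+e_Q(X),\label{eq:N}\\
\beta_Q^0(X)\lesssim\gamma_Q\fint_Q|JX|+\theta^{-1}e_Q(X).\label{eq:ppa}
\end{gather}
\end{lemma}

\begin{proof}
Bochner's inequality and \eqref{eq:coercive} give $\|\nabla JP_\ell X\|\lesssim\|\Delta f_\ell\|+\|\Gamma v_\ell\|+\|JX\|$. The bound for the sum then follows from the spectral theorem for $\Delta$ and $\Gamma^*\Gamma$. The first estimate in \eqref{eq:N} holds because $\alpha_Q(Dz)\le\ell^{-1}\|z\|_Q$.

For the second, let $w=JP_\ell X$ and $a=\|w\|_Q$. We may assume that $e_Q(X)<a$. Then $\xi=w/\max(|w|,a)$ is allowed in \eqref{eq:ibp}, and $(w,\xi)\ge a-2\bigl||w|-a\bigr|$. Fix $\nu$ with $\fint_Q\psi_{Q,\nu}\ge1/2$. By \eqref{eq:poincare} and \eqref{eq:ibp},
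\[
\frac a2\le\fint_Q\psi_{Q,\nu}(w,\xi)+Ce_Q(X)\le\fint_Q|JX|+C'e_Q(X).
\]
Finally, \eqref{eq:ppa} follows from \eqref{eq:N} and from \eqref{eq:gamma} applied to $P_\ell X$.
\end{proof}

\subsection{Carleson estimate}
The induction hypothesis enters only through the following construction of test functions.

\begin{lemma}\label{lem:test}
Let $S\in\DD^*$ and $0<s\le\ell(S)$. Let $(\phi,v)$ be a pair with $\phi\in H^1_{\rm loc}\cap L^\infty$ and $v\in L^2_{\rm loc}$, and put $a=\|d\phi\|_S+\|W^{1/2}\phi\|_S+\|v\|_S$. There are $f\in H^1$ and $y\in\dom(\Gamma^*)$ such that
\begin{gather*}
\|df\|+\|\Gamma^*y\|+s^{-1}(\|f\|+\|y\|)\lesssim a|S|^{1/2},\\
\sum_{Q\subseteq S}|Q|\,\beta_Q(\phi+f,v+\Gamma^*y)^2\lesssim(\ell(S)/s)^2a^2|S| .
\end{gather*}
\end{lemma}

\begin{proof}
The section $v_0=\1_{\widehat S}(v,\Gamma(\Sigma\phi))$ has $\|v_0\|\lesssim a|S|^{1/2}$. Let $(u,y)$ be its corrector at scale $s$. Applying Proposition~\ref{prop:frames}(ii) $m$ times, we write $u=\Sigma f+u'$ with $u'\in\V_{m+1}$. The first estimate follows from \eqref{eq:corrector}. For $Q\subseteq S$,
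\[
\beta_Q(\phi+f,v+\Gamma^*y)\le\alpha_Q(P_s^Bv_0)+\alpha_Q(0,\Gamma u')\le\ell(Q)\|DBP_s^Bv_0\|_Q+\alpha_Q(0,\Gamma u').
\]
We sum the first term using \eqref{eq:corrector}, and the second using $(\mathrm I_{m+1})$.
\end{proof}

We first apply this to constants. Let $c_1,\dots,c_k$ be the standard basis of $\mathbb C^k$. Let $f,y$ be given by Lemma~\ref{lem:test} for $(h_Sc_i,0)$ and $s=\ell(S)$. Put
\[
Y_S^i=(f^i,\Gamma^*y),\qquad f^i\coloneqq\chi_S(h_S-1)c_i+f,
\]
and let $\Phi_S\coloneqq\sum_i|f^i|$ and $\omega_Q^S\coloneqq\sum_i\beta_Q((c_i,0)+Y_S^i)$. The pairs $Y_S^i$ are admissible, and
\begin{equation}\label{eq:const1}
\sum_i\|JY_S^i\|^2+\|d\Phi_S\|^2+\frac{\|\Phi_S\|^2}{\ell(S)^2}+\sum_{Q\subsetneq S}|Q|(\omega_Q^S)^2\lesssim\capa(S).
\end{equation}
Since $\mu_Q\le\sum_i\beta_Q(c_i,0)$, the triangle inequality and \eqref{eq:mu} give
\begin{equation}\label{eq:const2}
\mu_Q\le\omega_Q^S+\sum_i\beta_Q^0(Y_S^i)+\mu_Q\langle\Phi_S\rangle_Q .
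\end{equation}

\begin{prop}\label{prop:carleson}
There is a structural $\theta$ such that, for every cube $R$,
\[
\sum_{Q\subseteq R,\ \eps_Q\le\theta^2}\gamma_Q^2|Q|\lesssim|R| .
\]
\end{prop}

\begin{proof}
Let $\mathcal G$ be the family of $Q\in\DD^*$ with $Q\subseteq R$, $\eps_Q\le\theta^2$ and $\gamma_Q>0$.

\emph{Step 1: extremal directions.} For $Q\in\mathcal G$, choose a regular pair $X_Q$ with $\|JX_Q\|_Q=1$, whose function has mean zero on $\widehat Q$, such that
\begin{equation}\label{eq:extremal}
(1-\theta)\gamma_Q\le\beta_Q^0(X_Q)-C_1\theta^{-1}\ell\|\nabla JX_Q\|_Q .
\end{equation}
Then $\ell\|\nabla JX_Q\|_Q\le\theta$. Put $\xi_Q\coloneqq JX_Q/\max(1,|JX_Q|)$. By \eqref{eq:poincare},
\begin{equation}\label{eq:xi}
\ell\|\nabla\xi_Q\|_Q\le\theta,\qquad\|JX_Q-\xi_Q\|_Q\le\bigl\||JX_Q|-1\bigr\|_Q\lesssim\theta .
\end{equation}

\emph{Step 2: test pairs.} Let $S\in\mathcal G$ and write $X_S=(p,v)$. Let $\tilde p=p/\max(1,\theta|p|/\ell(S))$ and $\phi=h_S\tilde p$. Since $|\tilde p|\le\ell(S)/\theta$ and $\eps_S\le\theta^2$,
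\[
\|W^{1/2}\phi\|_S+\|\tilde p\,dh_S\|_S\lesssim\theta .
\]
Next, $|h_Sd\tilde p-dp|\le2q|JX_S|$, where $q=\max(1-h_S,\1_{\{|p|>\ell(S)/\theta\}})\le1$. The Poincar\'e and Chebyshev inequalities give $\|q\|_S\lesssim\theta$. With \eqref{eq:xi} we obtain
\[
\|d(\phi-p)\|_S\lesssim\theta,\qquad\|\phi\|_S\le\|p\|_S\lesssim\ell(S).
\]
Let $f,y$ be given by Lemma~\ref{lem:test} for $(\phi,v)$ and $s=\nu^2\ell(S)$. Define
\[
Y_S\coloneqq(\chi_S(\phi-p)+f,\Gamma^*y),\qquad T_S\coloneqq X_S+Y_S ,
\]
and let $t_S$ be the function in the pair $T_S$. Then $Y_S$ is admissible, $\|JY_S\|^2\lesssim|S|$ and $\|t_S\|_S\lesssim\ell(S)$. Where $\chi_S=1$, we have $T_S=(\phi+f,v+\Gamma^*y)$. By \eqref{eq:xi}, \eqref{eq:ibp} and \eqref{eq:thin},
\[
\Real\fint_S(JT_S,\xi_S)\ge1-C(\theta+\nu+\nu^{\eta/2}).
\]
Fix a structural $\nu$ such that this is at least $3/4$ for all small $\theta$. Then also
\begin{equation}\label{eq:Tgood}
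\sum_{Q\subsetneq S}|Q|\beta_Q(T_S)^2\lesssim|S| .
\end{equation}

\emph{Step 3: stopping time.} Let $G_S$ be the set of $x\in S$ such that all cubes $Q$ with $x\in Q\subseteq S$, of any generation, satisfy
\begin{gather}
\Real\fint_Q(JT_S,\xi_S)\ge\tfrac12,\label{eq:g1}\\
\|JX_S\|_Q+\|JY_S\|_Q+\ell(S)^{-1}\|t_S\|_Q\le L,\label{eq:g2}\\
\ell(S)\|\nabla\xi_S\|_Q+\|\Phi_S\|_Q+\ell(S)\sum_i\|JY_S^i\|_Q\le L\theta .\label{eq:g3}
\end{gather}
Let $G$ be what remains of $S$ after removing the maximal cubes where \eqref{eq:g1} fails. Then
\[
\tfrac34|S|\le\tfrac12|S|+\int_G|JT_S|\le\tfrac12|S|+C|G|^{1/2}|S|^{1/2},
\]
so $|G|\gtrsim|S|$. By the weak type bound for $\mathcal M$, together with Step 2, \eqref{eq:const1} and \eqref{eq:xi}, the cubes where \eqref{eq:g2} or \eqref{eq:g3} fails cover measure $\lesssim L^{-2}|S|$. We can therefore fix a structural $L$, independent of $\theta$, such that $|G_S|\gtrsim|S|$.

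\emph{Step 4: sectorial decomposition in the fibres.} Go through $\mathcal G$ in order of decreasing side length. \emph{Attach} $Q$ to an already selected cube $S\supsetneq Q$ if there is one with
\[
Q\cap G_S\ne\emptyset\qquad\text{and}\qquad\|\xi_S-\xi_Q\|_Q\le\theta^{1/2}.
\]
Otherwise \emph{select} $Q$.

Let $S'\subsetneq S$ both be selected, and let $x\in G_S\cap G_{S'}$ be a Lebesgue point of $\zeta=|\xi_S-\xi_{S'}|$. Then $\|\zeta\|_{S'}>\theta^{1/2}$. By \eqref{eq:g3}, $\|d\zeta\|_Q\le2L\theta/\ell(S')$ whenever $x\in Q\subseteq S'$. Telescoping the Poincar\'e inequality along these cubes gives $\|\zeta-\zeta(x)\|_{S'}\lesssim\theta$. Hence $\zeta(x)\ge\theta^{1/2}/2$ if $\theta$ is small.

So for almost every $x$, the vectors $\xi_S(x)$ with $S$ selected and $x\in G_S$ are $\theta^{1/2}/2$-separated in the unit ball of $\mathcal J_x$. Their number is bounded in terms of $\theta$ and the rank. Thus
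\begin{equation}\label{eq:sparse}
\sum_{S\text{ selected}}|S|\lesssim\sum_{S\text{ selected}}|G_S|\lesssim_\theta|R| .
\end{equation}

\emph{Step 5: attached cubes.} Let $Q$ be attached to $S$, write $\ell=\ell(Q)$, and put
\[
\rho_Q\coloneqq\beta_Q(T_S)+e_Q(Y_S)+\ell\|\nabla JX_S\|_Q+\ell(S)\Bigl(\omega_Q^S+\sum_ie_Q(Y_S^i)\Bigr).
\]
By \eqref{eq:Tgood}, \eqref{eq:const1}, Lemma~\ref{lem:ppa} and Step 1, the sum of $|Q|\rho_Q^2$ over the cubes attached to $S$ is $\lesssim|S|$. In view of \eqref{eq:sparse} and $\gamma_S\le C_1$, it remains to prove that $\gamma_Q\lesssim\theta^{-1}\rho_Q$. We may assume that $\rho_Q\le\theta$.

The pair $Z\coloneqq X_S+P_\ell Y_S$ is regular, and $\ell\|\nabla JZ\|_Q\le\rho_Q$. By \eqref{eq:N} and \eqref{eq:g2}, $\|JZ\|_Q\le C_2$ for a structural $C_2\ge1$. Starting from \eqref{eq:g1}, we make four replacements.
\begin{itemize}
\item Replacing $\xi_S$ by $\xi_Q$ costs $O(\theta^{1/2})$, by \eqref{eq:g2}.
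\item Replacing $JT_S$ by $JZ$ costs $O(\theta^{\eta/4})$. Here we use $T_S-Z=Y_S-P_\ell Y_S$, and \eqref{eq:ibp} and \eqref{eq:thin} with $\nu=\theta^{1/2}$.
\item Averaging over $\widehat Q$ instead of $Q$ costs $O(\theta)$, by the $L^1$ Poincar\'e inequality for the function $(JZ,\xi_Q)$.
\item Replacing $\xi_Q$ by $JX_Q$ costs $O(\theta)$, by \eqref{eq:xi}.
\end{itemize}
Hence $\Real\fint_{\widehat Q}(JZ,JX_Q)\ge1/4$ for small $\theta$. With $a=1/(4C_2^2)$, it follows that $\|J(X_Q-aZ)\|_Q\le1-a/8$. Applying \eqref{eq:gamma} to $X_Q-aZ$, we get from \eqref{eq:extremal} that
\[
(1-\theta)\gamma_Q\le a\beta_Q^0(Z)+(1-a/8)\gamma_Q+aC_1\theta^{-1}\rho_Q .
\]
If $\theta\le a/16$, then \eqref{eq:N}, \eqref{eq:mu} and \eqref{eq:g2} yield
\[
\gamma_Q\lesssim\beta_Q^0(Z)+\theta^{-1}\rho_Q\lesssim\beta_Q^0(T_S)+\theta^{-1}\rho_Q\lesssim\ell(S)\mu_Q+\theta^{-1}\rho_Q .
\]
On the other hand, $\langle\Phi_S\rangle_Q\le1/2$ by \eqref{eq:g3}, for small $\theta$. So \eqref{eq:const2}, \eqref{eq:ppa} and \eqref{eq:g3} give
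\[
\ell(S)\mu_Q\lesssim\theta\gamma_Q+\theta^{-1}\rho_Q .
\]
We fix $\theta$ so small that all the conditions above hold and the term $\theta\gamma_Q$ can be absorbed.
\end{proof}

From now on $\theta$ is fixed. Lemma~\ref{lem:ppa} and the dyadic Carleson embedding theorem show that
\begin{equation}\label{eq:regular}
\sum_{\eps_Q\le\theta^2}|Q|\,\beta_Q^0(X)^2\lesssim\|JX\|^2\qquad\text{for all admissible }X.
\end{equation}

\subsection{Capacity estimate}
We turn to the zero order part. Put $m_Q\coloneqq|Q|\mu_Q^2$ for $Q\in\DD^*$, and $m_Q\coloneqq0$ otherwise.

\begin{prop}\label{prop:capacity}
There is a structural $\delta\le\theta^4$ such that $\sum_{Q\preceq S}m_Q\lesssim\capa(S)$ for every cube $S$.
\end{prop}

\begin{proof}
Let $K$ be the best constant. It is finite, since $\DD^*$ is finite and $m_Q\lesssim\capa(Q)\lesssim_\tau\capa(S)$ for $Q\subseteq S$ in $\DD^*$. Fix $S\in\DD^*$. The term $Q=S$ is bounded by \eqref{eq:mu}. For the cubes $Q\subsetneq S$ with $\langle\Phi_S\rangle_Q\le1/2$, we use \eqref{eq:const2}, \eqref{eq:regular} and \eqref{eq:const1}. This gives
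\begin{equation}\label{eq:absorb}
\sum_{Q\preceq S}m_Q\le C\capa(S)+2\sum_{Q\preceq S}m_Q\langle\Phi_S\rangle_Q .
\end{equation}
We estimate the last sum by a dyadic potential, in the manner of~\cite{HW}. Let $G=|d\Phi_S|+\Phi_S/\ell(S)$, so that $\|G\|^2\lesssim\capa(S)$. By the $L^1$ Poincar\'e inequality,
\[
\langle\Phi_S\rangle_Q\lesssim\sum_{Q\subseteq R\subseteq S}\ell(R)\langle G\rangle_R .
\]
For $R\subseteq S$, let $M_R$ be the sum of $m_Q$ over all $Q\subseteq R$ with $Q\preceq S$. Such cubes satisfy $Q\preceq R$, so $M_R\le K\capa(R)$. The last sum in \eqref{eq:absorb} is
\[
\lesssim\sum_{R\subseteq S}M_R\ell(R)\langle G\rangle_R\le\int\Psi\,\mathcal MG,\qquad\Psi\coloneqq\sum_{R\subseteq S}\frac{M_R\ell(R)}{|R|}\1_R .
\]
Since $\sum_{R'\subseteq R}M_{R'}\ell(R')\lesssim M_R\ell(R)$, expanding the square gives
\[
\|\Psi\|^2\lesssim\sum_{R\subseteq S}\frac{M_R^2\ell(R)^2}{|R|}\le K\sum_{R\subseteq S}\eps_R^2M_R\le K\delta M_S\le K^2\delta\capa(S).
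\]
Thus $K\le C+C\delta^{1/2}K$ with $C$ independent of $\delta$, and we take $\delta$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $m\ge1$, and let $u\in\V_m$. By Proposition~\ref{prop:frames}, $u=\Sigma f+u'$ with $u'\in\V_{m+1}$ and $|f|\lesssim|u|$. Since $\V_m\subseteq\V_i$ for $i\le m$, the same proposition gives
\[
\|u'\|_{H^1}^2+\|f\|_{H^1}^2+\int W|f|^2\lesssim\|u\|_{H^1}^2 .
\]
The term $u'$ is covered by $(\mathrm I_{m+1})$. Let $\varphi=|f|$. If $\eps_Q^2>\delta$, we use $\beta_Q(f,0)\lesssim\ell^{-1}\|\varphi\|_Q$. Otherwise we use $\beta_Q(f,0)\le\beta_Q^0(f,0)+\mu_Q\langle\varphi\rangle_Q$. By \eqref{eq:regular} and Propositions~\ref{prop:capacity} and~\ref{prop:hardy},
\[
\sum_Q|Q|\beta_Q(f,0)^2\lesssim\|df\|^2+\mathcal E(\varphi)\lesssim\|u\|_{H^1}^2 .
\]
This is $(\mathrm I_m)$. After $r$ steps we reach $(\mathrm I_1)$, which is \eqref{eq:goal1}. We may now take $m=0$. Then $\eps_Q=0$ for all $Q$, and \eqref{eq:regular} is \eqref{eq:goal2}.
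\end{proof}

\section{Hodge--Dirac and spin Dirac operators}\label{sec:appl}

We use McIntosh's theorem~\cite{McI}: if a bisectorial operator $T$ and its adjoint satisfy quadratic estimates over $(0,\infty)$, then $T$ has a bounded holomorphic functional calculus on $\overline{\ran(T)}$. In particular $\operatorname{sgn}T$ is bounded, and $\|(T^2)^{1/2}u\|\eqsim\|Tu\|$ with equal domains. We need the following standard local version.

\begin{lemma}\label{lem:calculus}
Let $T$ be bisectorial on a Hilbert space, and let $T$ and $T^*$ satisfy quadratic estimates over $(0,1)$. Then $\|(I+T^2)^{1/2}u\|\eqsim\|u\|+\|Tu\|$, with equal domains. If operators $T_\zeta$, $|\zeta|<1$, satisfy these hypotheses uniformly and have resolvents holomorphic in $\zeta$, then
\[
\|T_\zeta(I+T_\zeta^2)^{-1/2}-T_0(I+T_0^2)^{-1/2}\|\lesssim|\zeta| .
\]
\end{lemma}

\begin{proof}
Let $\widetilde T=\begin{bsmallmatrix}T&I\\I&-T\end{bsmallmatrix}$, whose square is $I+T^2$ in each component. The formula $(z-\widetilde T)^{-1}=(z+\widetilde T)(z^2-1-T^2)^{-1}$ shows that $\widetilde T$ is bisectorial and invertible. Invertibility gives the quadratic estimate over $(1,\infty)$. The one over $(0,1)$ holds because $(I+it\widetilde T)^{-1}$ differs by $O(|t|)$ from the corresponding resolvent of $\diag(T,-T)$. The same applies to $\widetilde T^*$, and the first claim follows. The operator $\operatorname{sgn}\widetilde T_\zeta$ is a strong limit of uniformly bounded Dunford integrals, so it is holomorphic in $\zeta$. Apply the Schwarz lemma to its upper left entry.
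\end{proof}

\subsection{Differential forms}\label{sec:hodge}
Write $(d+d^*)^2=\nabla^*\nabla+\mathscr R$ on the bundle $\Lambda$ of complex forms, where $\mathscr R$ is the Weitzenb\"ock curvature. Let $B\in L^\infty(\mathsf{End}\,\Lambda)$ satisfy $\Real(Bv,v)\ge\kappa_B|v|^2$ pointwise. It need not preserve degrees. By~\cite[\S2, \S6]{AKM}, $\Pi_B$ is bisectorial, its resolvents depend holomorphically on $B$, and
\begin{equation}\label{eq:hodge}
L^2(\Lambda)=\nul(\Pi_B)\oplus B^{-1}\overline{\ran(d^*)}\oplus\overline{\ran(d)},
\end{equation}
with bounds depending only on $\kappa_B$ and $\|B\|_\infty$.

\begin{theorem}\label{thm:hodge}
Let $0<t_0\le\infty$, and let $M$ be complete with $\Ric\ge-t_0^{-2}$. Assume that $n\le4$, or that $\mathscr R\ge-t_0^{-2}$ on all forms of one parity. Then \eqref{eq:QE} holds for all $u\in L^2(\Lambda)$, with a constant depending only on $n$, $\kappa_B$ and $\|B\|_\infty$.
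\end{theorem}

\begin{proof}
If $n\le4$, odd forms have degree $1$, $n-1$ or $n$. In these degrees $\mathscr R$ is $\Ric$, is conjugate to $\Ric$ by a local Hodge star, or vanishes. So the second assumption holds in all cases. Rescaling the metric, and using monotone convergence if $t_0=\infty$, we may assume that $t_0=1$. By completeness, forms of the good parity in $\dom(d)\cap\dom(d^*)$ lie in $H^1$, with
\begin{equation}\label{eq:gaffney}
\|\nabla u\|^2\le\|du\|^2+\|d^*u\|^2+\|u\|^2 .
\end{equation}

On $\Lambda\oplus\Lambda$, let $D(u_1,u_2)=(d^*u_2,du_1)$ and $\mathbf B=\diag(B^{-1},B)$. Let $E$ consist of the pairs of forms of the good parity, and $F$ of those of the other parity. Then $D$ exchanges $E$ and $F$, so it has the form required in \S\ref{sec:main}, with $\Gamma=D|_E$. If $(u_1,u_2)\perp\nul(\Gamma)$, then $d^*u_1=0$ and $du_2=0$. Hence \eqref{eq:gaffney} gives \eqref{eq:coercive}, and Theorem~\ref{thm:main} applies to $D\mathbf B$.

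By \eqref{eq:hodge}, $U(v_1,v_2)=B^{-1}v_1+v_2$ is an isomorphism from $\overline{\ran(D)}$ onto a complement of $\nul(\Pi_B)$. On $\overline{\ran(D)}$ we have
\[
\Pi_BU(v_1,v_2)=dB^{-1}v_1+B^{-1}d^*Bv_2=UD\mathbf B(v_1,v_2),
\]
with equal domains. This proves \eqref{eq:QE}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:intro}]
The adjoint of $\Pi_B$ is similar to $\Pi_{B^*}$, and $\|\Pi_Bu\|\eqsim\|du\|+\|d^*Bu\|$ by \eqref{eq:hodge}. So (i) follows from Theorem~\ref{thm:hodge}, Lemma~\ref{lem:calculus} and McIntosh's theorem.

For (ii), the $L^2$ product of $\tilde g$ is $\langle B\cdot,\cdot\rangle$ for a multiplier $B\eqsim I$ with $b\coloneqq\|B-I\|_\infty\lesssim\|\tilde g-g\|_\infty$. The Hodge--Dirac operator of $\tilde g$ is $\Pi_B$. If $0<b<1/2$, apply Lemma~\ref{lem:calculus} to the coefficients $I+\zeta(B-I)/(2b)$. If $b\ge1/2$, use (i).

For (iii), take $\Gamma=d$ from $1$-forms to $2$-forms and $B=\diag(I,A)$. In every dimension, \eqref{eq:gaffney} holds on $1$-forms and gives \eqref{eq:coercive}. Apply Theorem~\ref{thm:main} and Lemma~\ref{lem:calculus} to $DB$, whose square is $d^*Ad$ on the first component.
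\end{proof}

\subsection{Spinors}
Let $M$ be spin, with spinor bundle $E$. Given a locally Lipschitz metric $\tilde g$, let $b$ be the positive symmetric endomorphism with $\tilde g(b\cdot,b\cdot)=g$. As in~\cite{BG}, $b$ identifies the two spinor bundles. After multiplying by the square root of the ratio of the volume densities, we obtain a unitary identification of the $L^2$ spaces. We use it to regard $\mathcal D_{\tilde g}$ as an operator on $L^2(E)$.

\begin{theorem}\label{thm:spin}
There is $\rho_0=\rho_0(n)>0$ with the following property. Let $(M,g)$ be a complete spin manifold with $\Ric\ge-1$. If $\|\tilde g-g\|_\infty\le\rho_0$ and $\|\nabla\tilde g\|_\infty\le C_3$, then \eqref{eq:Riesz} holds, with a constant depending only on $n$ and $C_3$.
\end{theorem}

The smallness condition is harmless, since the left side of \eqref{eq:Riesz} is at most $2$ for any two self-adjoint operators.

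\begin{proof}
For a closed, densely defined operator $T$, let $\mathcal F(T)=T(I+T^*T)^{-1/2}$. Then $\|\mathcal F(T)\|\le1$ and $\mathcal F(T)^*=\mathcal F(T^*)$. Let $\Gamma u=(u,\nabla u)$, for which \eqref{eq:coercive} is trivial.

\emph{(a) A perturbation estimate.} Let $T_i=a_i\Gamma$, $i=0,1$, have domain $H^1(E)$. Assume that the $a_i$ are bounded multipliers and that $\|u\|_{H^1}\lesssim\|T_iu\|+\|u\|$. We claim that
\begin{equation}\label{eq:F}
\|\mathcal F(T_1)-\mathcal F(T_0)\|\lesssim\|a_1-a_0\|_\infty .
\end{equation}
We may assume that the right side is small. Put $A_i=\diag(I,0)+2a_i^*a_i$ and $B_i=\diag(I,A_i)$. Then $I+\Gamma^*A_i\Gamma=2(I+T_i^*T_i)$, so
\[
DB_i\bigl(I+(DB_i)^2\bigr)^{-1/2}(u,0)=2^{-1/2}\bigl(0,\Gamma(I+T_i^*T_i)^{-1/2}u\bigr).
\]
All $B$ in a fixed $L^\infty$ ball around $B_0$ satisfy \eqref{eq:accretive} uniformly, and the resolvents of $DB$ are holomorphic there. Theorem~\ref{thm:main} and Lemma~\ref{lem:calculus} show that the two operators $\Gamma(I+T_i^*T_i)^{-1/2}$ are bounded and differ by $O(\|a_1-a_0\|_\infty)$. Multiplying by $a_i$ gives \eqref{eq:F}.

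\emph{(b) Comparison of the Dirac operators.} Let $\rho=\|\tilde g-g\|_\infty$. In an orthonormal frame $(e_i)$, let $S=\sum_ie_i\cdot\nabla_{(b-I)e_i}$. Its formal adjoint is $S^\dagger=S+(\operatorname{div}b)\cdot{}$. By the comparison formula of~\cite{BG},
\[
\mathcal D_{\tilde g}=\mathcal D_g+\tfrac12(S+S^\dagger)+Z,\qquad Z=\mathcal Z(b)\nabla b,
\]
where $\mathcal Z$ is a universal smooth function. The multiplier $Z$ is Hermitian, since the other terms are symmetric. Also by~\cite{BG}, the first variation of the Dirac operator in a direction $\dot g$ is
\[
-\tfrac12\sum_ie_i\cdot\nabla_{\dot ge_i}+\tfrac14(d\operatorname{tr}\dot g-\operatorname{div}\dot g)\cdot{}.
\]
Our volume normalisation removes the term $d\operatorname{tr}\dot g$. What is left is the first variation of $\frac12(S+S^\dagger)$. Hence $\mathcal Z(I)=0$, and $|Z|\lesssim\rho\,C_3$.

Define, on $H^1(E)$,
\[
T\coloneqq\mathcal D_g+\tfrac12S+Z,\qquad T'\coloneqq\mathcal D_g+\tfrac12S^\dagger+Z=\mathcal D_{\tilde g}-\tfrac12S .
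\]
The Lichnerowicz formula gives $\|\nabla u\|^2\le\|\mathcal D_gu\|^2+\frac n4\|u\|^2$. So, for small $\rho_0$, the operators $T$, $T'$ and $\mathcal D_{\tilde g}$ are perturbations of $\mathcal D_g$ with relative bound at most $1/2$. In particular they satisfy the hypotheses in (a). By the Kato--Rellich theorem, $\mathcal D_{\tilde g}$ and $\begin{bsmallmatrix}0&T'\\T&0\end{bsmallmatrix}$ are self-adjoint on $H^1$, so $T'=T^*$. Two applications of \eqref{eq:F} now give
\[
\|\mathcal F(\mathcal D_{\tilde g})-\mathcal F(\mathcal D_g)\|\le\|\mathcal F(\mathcal D_{\tilde g})-\mathcal F(T^*)\|+\|\mathcal F(T)-\mathcal F(\mathcal D_g)\|\lesssim\rho .\qedhere
\]
\end{proof}

\appendix

\section{Frames}\label{app:frames}
We test the stability of a minimiser with projections of coordinate directions. This device comes from harmonic maps into spheres~\cite{SU}. For high-dimensional targets and Ginzburg--Landau energies, see~\cite{KS}.

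\begin{lemma}\label{lem:GL}
Let $E'_x\subseteq E_x$ be subspaces, and let $\V=\{u\in H^1(E):u(x)\in E'_x\text{ a.e.}\}$. There is $\sigma\in\V^{40}$ with $|\sigma|\le1$ such that, with $V\coloneqq\tau^{-2}\1_\Omega(1-|\sigma|^2)$,
\[
\int(|\nabla\sigma|^2+V)|u|^2\lesssim\|u\|_{H^1}^2,\qquad u\in\V .
\]
\end{lemma}

\begin{proof}
On the closed subspace $\V^{40}$ of $H^1(E)^{40}$, minimise
\[
\|\sigma\|_{H^1}^2+\frac1{2\tau^2}\int_\Omega(1-|\sigma|^2)^2 .
\]
Truncation does not increase this energy. By weak compactness and Rellich's theorem, there is a minimiser $\sigma=(\sigma^1,\dots,\sigma^{40})$ with $|\sigma|\le1$. For bounded $U\in\V^{40}$, the first and second variations give
\begin{align}
\Real\langle\sigma,U\rangle_{H^1}&=\int V\Real(\sigma,U),\label{eq:var1}\\
\int V|U|^2&\le\|U\|_{H^1}^2+\frac2{\tau^2}\int_\Omega|(U,\sigma)|^2 .\label{eq:var2}
\end{align}
By truncation and monotone convergence, we may assume that $u$ is bounded. Then $I_1=\int|\nabla\sigma|^2|u|^2$ and $I_2=\int V|u|^2$ are finite. Taking $U=|u|^2\sigma$ in \eqref{eq:var1} gives $I_1\le I_2+2I_1^{1/2}\|\nabla u\|$, so
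\[
I_1\le2I_2+4\|\nabla u\|^2 .
\]
Next let $U_j=u\otimes c_j-(u,\sigma^j)\sigma$, where $c_1,\dots,c_{40}$ is the standard basis. We have $(U_j,\sigma)=(u,\sigma^j)(1-|\sigma|^2)$ and $\sum_j|(u,\sigma^j)|^2\le|u|^2$. Moreover
\[
38|u|^2\le\sum_j|U_j|^2\le40|u|^2,\qquad\sum_j|\nabla U_j|^2\le84|\nabla u|^2+16|u|^2|\nabla\sigma|^2 .
\]
Summing \eqref{eq:var2} over $j$, we obtain
\[
38I_2\le84\|u\|_{H^1}^2+16I_1+2I_2\le148\|u\|_{H^1}^2+34I_2 .
\]
This bounds $I_2$, and then $I_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:frames}]
Start with $E^1_x=E_x$. Given subspaces $E^m_x$, let $\V_m$, $\sigma_m$ and $V_m$ be as in Lemma~\ref{lem:GL}. This gives (i). Define
\[
E^{m+1}_x\coloneqq(I-2r\sigma_m\sigma_m^*)_+E^m_x\subseteq E^m_x .
\]
For $u\in\V_m$, put
\[
f\coloneqq\max\bigl(\sigma_m^*\sigma_m,\tfrac1{2r}\bigr)^{-1}\sigma_m^*u,\qquad u'\coloneqq u-\sigma_mf=(I-2r\sigma_m\sigma_m^*)_+u .
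\]
Lipschitz functions act on Hermitian matrices as Lipschitz maps in the Hilbert--Schmidt norm. Hence $|f|+|u'|\lesssim|u|$ and $|df|+|\nabla u'|\lesssim|\nabla u|+|\nabla\sigma_m||u|$. So (ii) follows from (i).

If $|\sigma_m(x)|^2\ge1/2$, then $\sigma_m\sigma_m^*$ has an eigenvalue at least $1/(2r)$ on $E^m_x$, and $\dim E^{m+1}_x<\dim E^m_x$. Therefore, at each $x\in\Omega$, either $E^{r+1}_x=0$ or $V_m(x)\ge1/(2\tau^2)$ for some $m\le r$. Since $\V_{r+1}\subseteq\V_m$, Lemma~\ref{lem:GL} gives (iii).
\end{proof}

\section{Hardy estimates}\label{app:hardy}
Let $\varphi\ge0$ with $\mathcal E(\varphi)<\infty$. Put $\varphi_j=e^{\ell_j^2\Delta}\varphi$, and $\varphi_Q^*=\sup_{\widehat Q}\varphi_j$ for $Q\in\DD_j$.

\begin{lemma}\label{lem:wolff}
We have $\sum_Q|Q|\,\ell(Q)^{-2}\eps_Q^4(\varphi_Q^*)^2\lesssim\mathcal E(\varphi)$.
\end{lemma}

\begin{proof}
Let $H=-\Delta+W$, defined as a form sum. We compare the non-negative functions $p_j=e^{2\ell_j^2\Delta}\varphi$ and $q_j=(I+\ell_j^2H)^{-1}\varphi$. Put
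\[
G_j\coloneqq|p_j-q_j|+\ell_j^2|\Delta p_j|+\ell_j^2|Hq_j| .
\]
Writing $p_j-q_j=(p_j-\varphi)+(\varphi-q_j)$, the spectral theorem for $\Delta$ and for $H$ gives $\sum_j\ell_j^{-2}\|G_j\|^2\lesssim\mathcal E(\varphi)$. Let $Q\in\DD_j$ and $a=\inf_{2\widehat Q}p_j$. Then $\varphi_Q^*\lesssim a$ by \eqref{eq:harnack}, so it suffices to prove
\begin{equation}\label{eq:aeps}
a\,\eps_Q^2\lesssim\fint_{2\widehat Q}G_j .
\end{equation}

We may assume that $a>0$. Let $\zeta=p_j-q_j$. Define $\Theta$ by $\Theta(0)=0$ and $\Theta'(s)=\min\{1,(1-s/a)_+\}$, and let $h=\Theta'(\zeta)$. On $2\widehat Q$ we have
\[
q_j\ge ah,\qquad(d\zeta,dh)=-a|dh|^2,\qquad|\Theta(\zeta)|\le|\zeta|,\qquad a(1-h)^2\le|\zeta| .
\]
Test the equation $Wq_j=Hq_j+\Delta p_j-\Delta\zeta$ with $\chi h$, where $\chi$ is as in \eqref{eq:cutoff}. Since $h\,d\zeta=d\Theta(\zeta)$, this gives
\[
a\int\chi\bigl(Wh^2+|dh|^2\bigr)\le\int\chi h\,(Hq_j+\Delta p_j)-\int\Theta(\zeta)\Delta\chi\lesssim\ell_j^{-2}\int_{2\widehat Q}G_j .
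\]
Using $h$ in Definition~\ref{def:cap} proves \eqref{eq:aeps}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hardy}]
We have $\|\varphi\|_Q\le\|\varphi-\varphi_j\|_Q+\varphi_Q^*$ for $Q\in\DD_j$. So the first sum is bounded by the spectral theorem and Lemma~\ref{lem:wolff}.

For $R\in\DD_j$, let $o_R=\sup_R|\varphi_{j+1}-\varphi_j|$. Write
\[
\varphi_{j+1}-\varphi_j=e^{\ell_{j+1}^2\Delta}\bigl(I-e^{(\ell_j^2-\ell_{j+1}^2)\Delta}\bigr)\varphi .
\]
Then \eqref{eq:harnack} and the spectral theorem give
\begin{equation}\label{eq:osc}
\sum_R|R|\,\ell(R)^{-2}o_R^2+\sum_{R\in\DD_0}|R|(\varphi_R^*)^2\lesssim\|\varphi\|_{H^1}^2 .
\end{equation}

Let $Q\in\DD_k$ satisfy $\eps_Q^2\le\delta$, and let $Q=R_k\subseteq\dots\subseteq R_0$ be its ancestors. Let $i$ be the least index with $Q\preceq R_i$, and let $i'=\max(i-1,0)$. For $x\in Q$ and $i'\le l\le k$, \eqref{eq:harnack} and telescoping give
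\[
\langle\varphi\rangle_Q^2\lesssim\varphi_k(x)^2\le(\varphi_{R_l}^*)^2+\sum_{j=i'}^ko_{R_j}\bigl(2\varphi_{R_j}^*+o_{R_j}\bigr).
\]
If $i=0$, take $l=0$. Otherwise $\sum_{l=i'}^k\eps_{R_l}^2>\delta$, and we average over $l$ with these weights. In both cases $\langle\varphi\rangle_Q^2\lesssim_\delta\sum_{j=i'}^kb_{R_j}$, where
\[
b_R\coloneqq\bigl(\eps_R^2+\1_{\{R\in\DD_0\}}\bigr)(\varphi_R^*)^2+o_R(\varphi_R^*+o_R).
\]
A given cube $R$ occurs in this sum only if $Q=R$, or if $Q\preceq R'$ for a child $R'$ of $R$. By hypothesis, the sum of $m_Q$ over all such $Q$ is $\lesssim\capa(R)$. Therefore
\[
\sum_{\eps_Q^2\le\delta}m_Q\langle\varphi\rangle_Q^2\lesssim_\delta\sum_R\capa(R)\,b_R\lesssim\sum_R\frac{|R|}{\ell(R)^2}\bigl(\eps_R^4(\varphi_R^*)^2+o_R^2\bigr)+\sum_{R\in\DD_0}|R|(\varphi_R^*)^2 .
\]
Lemma~\ref{lem:wolff} and \eqref{eq:osc} finish the proof.
\end{proof}

\end{document}
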